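\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\CC{\mathbb C}
\def\A{\mathcal A}
\def\O{\mathcal O}
\def\n{\mathfrak n}
\def\m{\mathfrak m}
\def\p{\partial}
\def\ba{{\mathbf a}}
\def\bb{{\mathbf b}}
\def\pt{\mathrm{pt}}
\def\End{\operatorname{End}}
\def\ev{\operatorname{ev}}
\def\tr{\operatorname{tr}}
\def\ord{\operatorname{ord}}

\title[Quantum K-theory at roots of unity]
{Quantum K-theory at roots of unity\\ and nilpotents in quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any complex projective manifold of dimension $n$, we show that the curvature of its K-theoretic $D_q$-module at a root of unity is conjugate to the Adams transform of quantum multiplication. Together with the integrality of K-theoretic invariants, this implies that the nilradical $\n$ of generic big quantum cohomology satisfies $\n^{n+1}=0$, and that $\n^n=0$ if the manifold is uniruled. Consequently, in dimensions $n\geq 3$, no smooth Fano complete intersection of index one is ruled, and none of index two defined by equations of odd degrees is rational.
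\end{abstract}

\maketitle

\section*{Loop spaces at roots of unity}

We begin with a heuristic picture, which the proofs will not use. According to Givental \cite{G5}, the $S^1$-equivariant K-theory of the loop space of $X$ is a module over the algebra $D_q$ of line bundles $P$ and deck transformations $Q$, with $PQ=qQP$. At $q=1$ the algebra is commutative, and it acts by quantum multiplication.

When $q=\zeta$ is a primitive $m$th root of unity, $P^m$ and $Q^m$ are central. The loops fixed by $\zeta$ are the $m$-fold covers, and they form another copy of the loop space. So one expects $P^m$ and $Q^m$ to obey the relations which $P$ and $Q$ obey at $q=1$. For the toric $q$-hypergeometric functions of \cite{G5} this is visible directly. In the case of $\CC P^{N-1}$, iterating the equation $(1-P)^NI=QI$ gives
\[ Q^mI=\prod_{k=0}^{m-1}(1-q^{-k}P)^N I,\]
and at $q=\zeta$ the right side is $(1-P^m)^NI$.

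The rule $P\mapsto P^m$ is the Adams operation $\Psi^m$. In ordinary K-theory, $\Psi^p$ multiplies classes of codimension $j$ by $p^j$, to leading order. Thus, for a large prime $p$, it makes nilpotent classes divisible by $p$, but makes no nonzero class divisible by $p^{n+1}$, where $n=\dim X$. This is a roundabout way to see that a product of $n+1$ nilpotents vanishes. The usual reason, the grading, fails for the quantum product, which can lower degrees. We will see that the roundabout reason survives.

\section*{Two quantum theories}

Let $X$ be a connected complex projective manifold of dimension $n\geq 1$. We identify $K=K^0(X)\otimes\QQ$ (topological K-theory) with $H=H^{even}(X;\QQ)$ by the Chern character. Choose a basis $\phi_1=1,\dots,\phi_N=\pt$ of the lattice $K_\ZZ\subset K$, adapted to the filtration by the subspaces $H^{\geq 2j}$. Choose also line bundles $P_1,\dots,P_r$ such that the classes $p_i=-c_1(P_i)$ form a basis of $H^2(X;\ZZ)$ modulo torsion and are non-negative on curves. Let $Q_i$ be the corresponding Novikov variables.

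The structure constants of the big quantum product $*_\tau$ on $H$ belong to the ring $\Lambda_X$ of series
\[ \sum_d Q^de^{(\tau'',d)}f_d(\tau'),\]
where $\tau''$ is the $H^2$-component of $\tau\in H$, and the $f_d$ are polynomials in the other components. Denote by $QH(X)$ the resulting algebra over the field of fractions of $\Lambda_X$. This is quantum cohomology {\em at the generic point}. The fundamental solution $S_\tau=1+O(z^{-1})$ satisfies
\[ z\p_\alpha S_\tau=-S_\tau\circ(\alpha*),\qquad (zQ_i\p_{Q_i}-p_i)S_\tau=-S_\tau\circ(p_i*).\]

In K-theory we use the permutation-equivariant input $t=\sum y_a\phi_a$, and treat the $y_a$ as additional Novikov variables. Write $x=(Q,y)$, so that $\Psi^m(x_i)=x_i^m$, and put $P_i=1$, $p_i=0$ for the $y$-variables. Let $R=\ZZ[[x]]$, and let $F$ be its field of fractions. The pairing $(\phi,\psi)=\chi(X;\phi\otimes\psi)$ is unimodular on $K_\ZZ$. Define the operator $T(x,q)$ by
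\[ (T\phi,\psi)=(\phi,\psi)+\sum_{d,k}Q^dy^k\,
\chi\Big(X_{0,2+|k|,d}/S_k;\ \O^{vir}\,\frac{\ev_1^*\phi\ \ev_2^*\psi}{1-qL_2}\,\bigotimes_a\ev^*\phi_a^{\boxtimes k_a}\Big).\]
Here $X_{0,l,d}$ is the space of stable maps, $L_2$ is the cotangent line at the second marked point, and $S_k=\prod_a S_{k_a}$ permutes the last $|k|$ marked points. We have $T=1$ at $x=0$, and $T=1$ at $q=\infty$. The coefficient of each monomial in $x$ is a rational function of $q$ with poles only at roots of unity. Its Taylor coefficients at $q=0$ are {\em integer} matrices, being Euler characteristics. The same is then true of $T^{-1}$.

For an operator-valued function $M(x,q)$ put
\[ M^{[m]}(x,q):=\Psi^m\circ M(x^m,q^{m^2})\circ(\Psi^m)^{-1},\]
where $\Psi^m$ acts on $H^{2j}$ by $m^j$. We need the following two factorizations, which express the adelic characterization of \cite{GT} and \cite[Theorem 1]{G10}:
\begin{align}
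T&=\Delta_1\,S_{\tau}\,G &&\text{near $q=1$, where $q=e^z$,}\label{one}\\
T&=\Delta_\zeta\,T^{[m]}\,\Theta &&\text{near a primitive $m$th root of unity $\zeta\neq1$.}\label{zeta}
\end{align}
Here $G$ and $\Theta$ are invertible matrix power series in $(x,z)$ and $(x,q-\zeta)$ respectively, and $\tau=\tau(x)\in H[[x]]$ has $\tau(0)\in H^{\geq4}$. The operators $\Delta_1$ and $\Delta_\zeta$ do not depend on $x$. They are multiplications by invertible elements of $H((z))$ and $H_\CC[[q-\zeta]]$, and the scalar part of $\Delta_1$ is regular and nonzero at $z=0$. Their explicit form will play no role.

Let us explain the translation. In \cite{G10}, the J-function $f_1$ depends on inputs $t_1,t_2,\dots$ attached to cycles of lengths $1,2,\dots$. At the point where all of them equal $t$, the derivative of $f_1$ in the direction $\phi$ of the first input is $T\phi$. By the first criterion of that theorem, the expansion of $f_1$ at $q=1$ lies on the cone of fake quantum K-theory. So the columns of $T$ are tangent to this cone, and since $T=1$ at $x=0$, they form a basis of the tangent space over power series in $q-1$. The fake cone is $\Delta_1$ times the cohomological one \cite{CoG,GT}, whose tangent spaces are $S_\tau H[[z]]$. This gives \eqref{one}, with $\tau(0)$ the residue of $\log\Delta_1$. By the second criterion, the expansion of $f_1$ at $\zeta$ lies in $\Delta_\zeta\Psi^m$ of the same tangent space. This linear space does not depend on $t_1$, so differentiation gives \eqref{zeta}. The exponent $m^2$ appears because the local coordinate used there is $q^m$, and $\Psi^m$ raises it to the $m$th power.

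\section*{The curvature}

Define $q$-difference operators by
\[ \A_i:=T^{-1}\circ P_i\,q^{x_i\p_{x_i}}\circ T=A_i(x,q)\,q^{x_i\p_{x_i}}.\]
If $\zeta^m=1$, then $\A_i^m$ at $q=\zeta$ is linear over functions of $x$. It is called the {\em curvature}. Write $G_0$ for $G$ at $z=0$.

\medskip

{\tt Theorem 1.} {\em The matrices $A_i$ lie in $\End(K_\ZZ)[q][[x]]$. Their values $B_i=A_i(x,1)$ commute. After extension of scalars to the field of fractions of $\QQ[[x]]$, the algebra $F[B]$ which they generate is identified with $QH(X)$ by $\alpha\mapsto G_0^{-1}(\alpha*)G_0$. At a primitive $m$th root of unity, the curvature is}
\[ C_i=\Theta^{-1}B_i^{[m]}\,\Theta\,\big|_{q=\zeta}.\]

{\tt Proof.} We have $P_iq^{x_i\p_{x_i}}=\exp D_i$, where $D_i=zx_i\p_{x_i}-p_i$. By \eqref{one},
\begin{equation}\label{log}
T^{-1}\circ D_i\circ T=G^{-1}\circ(zx_i\p_{x_i}-\xi_i*)\circ G,\qquad \xi_i:=p_i+x_i\p_{x_i}\tau .
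\end{equation}
This has the form $zx_i\p_{x_i}+N_i$, where the matrix $N_i$ is regular at $z=0$ and nilpotent at $x=0$. Its exponential converges in power series of $(x,z)$, so $A_i$ is regular at $q=1$.

Near $\zeta$ put $q=\zeta e^z$. Then $P_iq^{x_i\p_{x_i}}=\zeta^{x_i\p_{x_i}}\exp D_i$. The first factor commutes with $T^{[m]}$, and
\[ (T^{[m]})^{-1}\circ D_i\circ T^{[m]}=zx_i\p_{x_i}+N_i^{[m]}/m .\]
By \eqref{zeta}, $A_i$ is regular at $\zeta$ too. Thus the coefficients of $A_i$ have no poles in $\CC$ and have integer Taylor series at $q=0$. So they are integer polynomials.

At $z=0$, \eqref{log} gives $B_i=G_0^{-1}\exp(-\xi_i*)G_0$. On the other hand, $T=1+t/(1-q)+O(y^2)$ at $Q=0$, so for the variable $y_a$ we find
\[ (1-B_a)/y_a\equiv\phi_a\otimes\ \pmod x.\]
Hence the vectors $\p\tau/\p y_a$ are independent at $x=0$. So $\tau=\tau(x)$ is a change of coordinates, and it embeds $\Lambda_X$ into $\QQ[[x]]$. The $N$ operators $1-B_a$ are independent, and therefore span the whole algebra of quantum multiplications, conjugated by $G_0$.

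Finally, \eqref{zeta} gives
\[ \A_i^m=\Theta^{-1}\circ(T^{[m]})^{-1}\circ P_i^mq^{mx_i\p_{x_i}}\circ T^{[m]}\circ\Theta
=\Theta^{-1}\circ A_i^{[m]}q^{mx_i\p_{x_i}}\circ\Theta ,\]
because $x_i\mapsto q^mx_i$ multiplies $x_i^m$ by $q^{m^2}$. Now set $q=\zeta$. \qed

\section*{Nilpotents}

From now on $m=p$ is a large prime unless stated otherwise, and $\pi=\zeta-1$. Let $w$ be the valuation of $\ZZ_p[\zeta]$ with $w(\pi)=1$, so that $w(p)=p-1$. Extend it to power series in $x$, and to matrices, by taking the minimum over all coefficients. Any fixed nonzero element of $R$ has $w=0$ for large $p$.

Let $\chi_i$ be the monic square-free part of the characteristic polynomial of $B_i$. Its coefficients lie in $R$, since $R$ is integrally closed. Let $\chi_i^{[p]}$ be obtained from it by $x\mapsto x^p$.

\medskip

{\tt Lemma.} {\em There is a constant $c\geq 1$ such that $w\big(\chi_i^{[p]}(C_i)\big)\geq p-c$ for all $i$ and all large $p$.}

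\medskip

{\tt Proof.} Drop the index $i$, and put $h=q-1$, $\sigma=q^{x_i\p_{x_i}}$. The matrix $A$ has entries in $R[[h]]$.

{\bf (i)} Let $f\in R$ be a nonzero multiple of $\chi(0)$ and of the discriminant of $\chi$. Let $O$ be the domain obtained from $R[f^{-1}]$ by adjoining the roots $b_j$ of $\chi$. It is finite \'etale over $R[f^{-1}]$, so $\sigma$ extends uniquely to an automorphism of $O[[h]]$ which is the identity modulo $h$. By enlarging $f$ we can invert any finite set of nonzero elements of $O$, and we will do so without comment.

The decomposition of $O^N$ into generalized eigenspaces of $B$ lifts to an $\A$-invariant decomposition of $O[[h]]^N$. Indeed, at each order in $h$ one has to invert $Y\mapsto BY-YB$ on the off-diagonal blocks, and the differences $b_j-b_k$ are units.

{\bf (ii)} Consider one block, of size $\ell$, with eigenvalue $b$. Put $\delta=(b^{-1}\A-1)/h$. Since $\sigma$ has infinite order, the cyclic vector lemma for difference modules provides a vector $u$ for which $u,\delta u,\dots,\delta^{\ell-1}u$ are independent. After truncating $u$, we may assume that they form a basis over $O((h))$. Write $\delta^\ell u=\sum_{k<\ell}a_k\delta^ku$, and let $\kappa\geq0$ be the least number with
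\[ \ord_h a_k\geq-\kappa(\ell-k)\quad\text{for all $k$.}\]
Adjoin $h^\kappa$, and put $\epsilon=h^\kappa\delta$. For a scalar $a$ we have
\begin{equation}\label{leib}
\epsilon(av)=\sigma(a)\,\epsilon v+h^{\kappa-1}(\sigma(a)-a)\,v .
\end{equation}
So $\epsilon$ preserves the lattice spanned by $u,\epsilon u,\dots,\epsilon^{\ell-1}u$.

Suppose that $\kappa>0$. Then, modulo positive powers of $h$, $\epsilon$ acts on this lattice as an $O$-linear companion matrix $E$, which is not nilpotent. We may assume that its nonzero entries are units. The powers of $h^{1-\kappa}\epsilon=b^{-1}\A-1$ tend to zero $h$-adically, so $\kappa<1$. As $\ord_ha_{\ell-1}$ is an integer, it follows that $\tr E=0$.

{\bf (iii)} None of the above depends on $p$. Now take $p>N$ with $w(f)=0$, and set $h=\pi$. We work in the completed field of fractions of $\ZZ_p[\zeta][[x]]$, with the $b_j$ and $\pi^\kappa$ adjoined. The $b_j$ generate an unramified extension. So $\sigma$ becomes an isometry with $\sigma^p=1$, and $w(\sigma(a)-a)\geq1$ whenever $w(a)\geq 0$. By \eqref{leib}, $\epsilon$ still preserves our lattice, and for $\kappa>0$ it still reduces to $E$. The matrices which relate the new bases to the $\phi_a$, and their inverses, have valuations bounded below independently of $p$.

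By Theorem 1, the eigenvalues of $C$ are roots of $\chi^{[p]}$. These roots reduce to the distinct elements $b_j^p$ of the residue field. Since $C\equiv B^p$ modulo $\pi$, {\em the curvature has a single eigenvalue $\gamma$ on our block.} On the other hand, with the unit $\beta=\prod_{k=0}^{p-1}\sigma^k(b)$, we have
\[ \beta^{-1}C=(1+\pi^{1-\kappa}\epsilon)^p
=1+\pi^{p(1-\kappa)}\Big(\epsilon^p+\sum_{0<k<p}\binom pk\pi^{(k-p)(1-\kappa)}\epsilon^k\Big).\]
The coefficients in the sum have valuations at least $(p-1)\kappa$. If $\kappa>0$, the bracket reduces to $E^p$. A traceless non-nilpotent matrix of size less than $p$ has at least two distinct eigenvalues, and so does its $p$th power. This is a contradiction.

Thus $\kappa=0$, and $\beta^{-1}C-1$ is divisible by $\pi^p$ on the lattice. Hence so is $C-\gamma$, and so is $\chi^{[p]}(C)$. Returning to the basis $\phi_a$ costs a bounded power of $\pi$. \qed

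\medskip

{\tt Theorem 2.} {\em Let $X$ be a complex projective manifold of dimension $n\geq1$, and let $\n$ be the nilradical of $QH(X)$. Then $\n^{n+1}=0$. If $\n^n\neq0$, then $\n^n$ is spanned by the class of a point, and $X$ is not uniruled.}

\medskip

{\tt Proof.} Nilradicals commute with field extensions in characteristic $0$. So we may work in $F[B]$, where $\n$ is generated by the elements $\chi_i(B_i)$.

{\bf (i)} For $v\in\End(K_\ZZ)\otimes R$ put
\[ \psi(v)=\Theta^{-1}v^{[p]}\Theta\,\big|_{q=\zeta}.\]
This is a ring homomorphism. It acts on scalars by $x\mapsto x^p$ and sends $B_i$ to $C_i$. Let $0\neq v\in\n^k$. After clearing denominators, $v$ is an $R[B]$-linear combination of products of $k$ of the generators. Then $\psi(v)$ has entries in $\ZZ[\zeta][[x]]$, and by the Lemma
\begin{equation}\label{est}
w(\psi(v))\geq k(p-c)\quad\text{for all large $p$.}
\end{equation}

Write $v=\sum v_\ba x^\ba$, and take $\ba$ minimal, in the componentwise order, with $v_\ba\neq0$. Let $j\leq n$ be the largest integer such that $v_\ba$ raises the filtration by $j$. The coefficient of $x^{p\ba}$ in $\psi(v)$ is
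\[ \Delta_\zeta\,\Psi^p\,v_\ba\,(\Psi^p)^{-1}\Delta_\zeta^{-1}.\]
Conjugation by a multiplication operator does not change the associated graded map. So the graded map of degree $j$ of this coefficient is $p^j$ times that of $v_\ba$, and $w(\psi(v))\leq j(p-1)$ for large $p$. Comparing with \eqref{est} and letting $p\to\infty$, we get $k\leq j\leq n$. Thus $\n^{n+1}=0$.

For $k=n$ we get more. Let $\Pi$ be the operator of multiplication by $\pt$. {\em If $v\neq0$ satisfies \eqref{est} with $k=n$, then $v_\ba$ is a multiple of $\Pi$.}

{\bf (ii)} Assume from now on that $0\neq v\in\n^n$, with $v_\ba=g\,\Pi$, $0\neq g\in\ZZ$. Consider
\[ Y(x,q)=T^{-1}\,\Pi\,T=\sum Y_\bb(q)\,x^\bb .\]
Fix $\bb$, and let $p$ exceed all its components. If $p\ba'\leq p\ba+\bb$, then $\ba'\leq\ba$. So only $v_\ba$ contributes to the coefficient of $x^{p\ba+\bb}$ in $\psi(v)$. In degrees up to $\bb$ we have $\Theta=\Delta_\zeta^{-1}T$, and $\Delta_\zeta$ commutes with $\Pi$. Therefore this coefficient equals $g\,p^nY_\bb(\zeta)$, and \eqref{est} gives
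\[ w(Y_\bb(\zeta))\geq-n(c-1).\]
For large $p$ the left side is the order of $Y_\bb$ at $q=1$. Hence the orders of the poles of all the $Y_\bb$ at $q=1$ are bounded.

{\bf (iii)} We show that these poles are absent. Suppose that their maximal order is $l>0$. Let $\bb$ be a minimal exponent for which it is attained, and let $Z\neq0$ be the value of $(q-1)^lY_\bb$ at $q=1$. Near a primitive root of unity of any order $m$, \eqref{zeta} and the equality $\Pi^{[m]}=m^n\Pi$ give
\begin{equation}\label{Y}
Y=m^{-n}\,\Theta^{-1}\,Y^{[m]}\,\Theta .
\end{equation}
In particular, a coefficient of $Y$ is regular there if $m$ exceeds all components of its exponent.

Let $p$ be large, and consider the rational function $(q^p-1)^lY_{p\bb}(q)$. By \eqref{Y} it has no poles at roots of unity of orders $1,p,p^2,\dots$. Its Taylor coefficients at $0$ are integers. So it is an integer polynomial divided by a product of cyclotomic polynomials whose indices are not powers of $p$. The values of those polynomials at $\zeta$ are $p$-adic units, and so the value of our function at $\zeta$ is $p$-integral.

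But $(q^{p^2}-1)/(q^p-1)$ equals $p$ at $q=\zeta$. Hence by \eqref{Y} the same value is
\[ p^{-n-l}\,\Delta_\zeta\,\Psi^p\,Z\,(\Psi^p)^{-1}\Delta_\zeta^{-1}.\]
As in (i), its valuation is at most $-l(p-1)<0$. This is a contradiction.

So $Y$ is regular at $q=1$, and by \eqref{Y} it is regular at all roots of unity. It is therefore equal to its value $\Pi$ at $q=\infty$. In other words, {\em $T$ commutes with $\Pi$.}

{\bf (iv)} Now $\Theta$ and the $B_i$ commute with $\Pi$ too, and $\psi(\Pi)=p^n\Pi$. Subtract from $v$ a multiple of $\Pi$, with coefficient in $R$, so that the matrix entry in the position of $\Pi$ vanishes identically. The difference still satisfies \eqref{est} with $k=n$, so it is zero by (i). Thus $\n^n=F\,\Pi$.

It remains to return to cohomology. Since $T$ preserves the line spanned by $\pt$, \eqref{one} gives $S_\tau G\,\pt=s\cdot\pt$. Here $s$ is a scalar series whose value at $x=0$ is a unit of $\QQ[[z]]$. Factor it as $s=s_-s_+$, where $s_-=1+O(z^{-1})$ and $s_+$ is an invertible power series in $(x,z)$. In the equality
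\[ s_+^{-1}G\,\pt=s_-S_\tau^{-1}\pt \]
the left side is a power series in $z$, and the right side is $\pt+O(z^{-1})$. So both equal $\pt$, and $G_0$ preserves the line of $\pt$. Hence $\n^n\subset QH(X)$ is this line, and in particular the line is an ideal.

Pairing with $1$, we find that $\alpha*\pt$ is the cup product $\alpha\cup\pt$ for all $\alpha$. Thus all genus $0$ invariants of nonzero degree with one point insertion and arbitrary further insertions from $H$ vanish. By the theorem of Koll\'ar \cite{Ko} and Ruan \cite{Ru}, a uniruled manifold has a nonzero invariant of this kind. \qed

\medskip

Both bounds are sharp. For an abelian variety $\n^n\neq0$. The Fano manifolds of index one considered below have $\n^{n-1}\neq0$.

\section*{Complete intersections}

Let $X$ be a smooth complete intersection of dimension $n\geq3$ and degrees $d_i\geq2$ in a projective space. Put $\ell=\sum(d_i-1)$. The index of $X$ is $n+1-\ell$.

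\medskip

{\tt Theorem 3.} {\em If the index is $1$, then $X$ is not birational to any product $X'\times\CC P^1$. If the index is $2$ and all $d_i$ are odd, then $X$ is not rational.}

\medskip

No generality assumption is made. For example, every smooth hypersurface of odd degree $n\geq 3$ in $\CC P^{n+1}$ is irrational.

The proof uses the flat connection
\[ \nabla_\alpha=\p_\alpha+z^{-1}(\alpha*),\qquad \nabla=z\p_z-z^{-1}U+\mu .\]
Here $U$ is multiplication by the Euler field, and $\mu$ acts on $H^{2j}$ by $j-\frac12\dim X$. Flatness gives $\p_\alpha U=\alpha*+[\alpha*,\mu]$. Let $e$ be the projector to a local factor of the algebra, and let $u$ be the eigenvalue of $U$ on that factor. Since $e$ commutes with $U$ and $\alpha*$, and $\p_\alpha e$ is off-diagonal, we get $\p_\alpha\tr(eU)=\tr(e\,\alpha*)$. That is,
\begin{equation}\label{du}
\p_\alpha u\ \text{ is the eigenvalue of $\alpha*$ on the same factor.}
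\end{equation}

{\tt Proof.} {\bf (i)} Let $\tilde V$ be the blow-up of a projective manifold $V$ along a smooth connected center $V'$ of codimension $k$. Iritani's theorem \cite[Theorem 1.1 and Corollary 1.2]{Ir} states the following. After an extension of the Novikov rings and an invertible formal change of variables, the quantum $D$-module of $\tilde V$ is the direct sum of that of $V$ and $k-1$ copies of that of $V'$. The isomorphism respects $\nabla$, and the quantum cohomology algebras decompose accordingly. By \cite{IK}, $V\times\CC P^1$ decomposes in the same way into two copies of $V$. We restrict these decompositions to even classes and even parameters.

Each summand is then taken at its generic point. Indeed, its coordinates are independent variables up to a shift, and degrees which become equal in the extended Novikov ring are still separated by the factors $e^{(\tau'',d)}$. Also, different summands have different eigenvalues of $U$, because their $H^0$-coordinates are independent.

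Consider two properties of $n$-dimensional manifolds, over the algebraic closure of the ground field:
\begin{itemize}
\item[(A)] $\n^{n-1}=0$.
\item[(B)] If the maximal ideal of a local factor has $\m^{n-2}\neq0$, and $\lambda$ is the eigenvalue of $U$ on this factor, then $\nabla$ has a nonzero flat section $e^{-\lambda/z}z^{-n/2}s(z)$, where $s$ is a formal Laurent series.
\end{itemize}
Neither is affected by field extensions. A center has dimension at most $n-2$, so by Theorem 2 its summands have $\n^{n-1}=0$. If one of its factors has $\m^{n-2}\neq0$, then by Theorem 2 the center has dimension $n-2$, and its point class spans an ideal in that factor. Then $e^{-\lambda/z}z^{1-n/2}\pt$ is flat. Thus blow-ups and blow-downs preserve both properties. By weak factorization \cite{AKMW}, (A) and (B) are birational invariants.

Since $QH(\CC P^n)$ is semisimple, rational manifolds have property (B). If our $X$ is birational to $X'\times\CC P^1$, with $X'$ smooth and projective, then $X'$ is rationally connected, hence uniruled. So $X$ has property (A), by the second part of Theorem 2 applied to $X'$. We will show that (A) fails for index $1$, and that (B) fails for index $2$ and odd degrees.

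{\bf (ii)} As $X$ is Fano, we may put $Q=1$ and work over $\CC[[\tau]]$; the divisor equation restores $Q$. First let $\tau$ lie in the subspace $H_{amb}$ spanned by the powers of the hyperplane class $\omega$. For such $\tau$ it is a subalgebra, and for odd $n$ it is all of $H$. At $\tau=0$ it is generated by $\tilde\omega$ with the relation \cite{G96}
\[ \tilde\omega^{\,n+1}=\Big(\prod d_i^{d_i}\Big)\,\tilde\omega^{\,\ell},\]
where $\tilde\omega=\omega+\prod d_i!$ for index $1$, and $\tilde\omega=\omega$ otherwise. The factor $\CC[\tilde\omega]/(\tilde\omega^\ell)$ lifts to a factor $M_0$ of rank $\ell$ over the ring of power series on $H_{amb}$.

This factor does not split. Put $\lambda=\tr(U|M_0)/\ell$, $W=(U-\lambda)|M_0$, and $s_k=\tr W^k$. The elements $W^j$, $j<\ell$, form a basis of $M_0$. By \eqref{du}, the derivative of $s_k$ along the vector field $W^j$ is
\[ k\,(s_{k+j-1}-s_js_{k-1}/\ell),\]
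and its derivative along the complementary factor is zero. Hence the ideal $(s_1,s_2,\dots)$ is stable under all derivations. It vanishes at $\tau=0$, so it is zero. Thus $W^\ell=0$ and $W^{\ell-1}\neq0$.

For index $1$ we have $\ell=n$. So (A) fails when $n$ is odd.

{\bf (iii)} Let the index be $1$ and $n\geq4$ be even. The monodromy group is Zariski dense in the orthogonal group of primitive cohomology \cite{Be,De}, and it preserves Gromov--Witten invariants. It therefore suffices to consider $\tau=\tau_{amb}+t\eta$, where $\eta$ is a primitive class with $(\eta,\eta)=1$. For such $\tau$, the space $H_{amb}\oplus\CC\eta$ is a subalgebra. We work over $\Bbbk[[t]]$, where $\Bbbk$ is the algebraic closure of the field of functions of $\tau_{amb}$.

At $t=0$, invariance shows that $\eta$ is an eigenvector of $H_{amb}$. It also shows that $\eta*\eta=\eta'*\eta'\in H_{amb}$ and $\eta*\eta'=0$ for a primitive unit vector $\eta'\perp\eta$. So $\eta*\eta$ is an eigenvector with zero square, and it is nonzero since $(\eta*\eta,1)=1$. Hence it is a nonzero multiple of $W^{n-1}$, and $W\eta=0$. Thus $M_0\oplus\Bbbk\eta$ is a local factor. It lifts to a factor $M_1$ over $\Bbbk[[t]]$ with basis $1,W,\dots,W^{n-1},\eta$, where now $W=(U-\lambda)|M_1$.

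Expand $W\eta$ in this basis; all coefficients are divisible by $t$. Subtract from $W$ the coefficient of $\eta$, and keep the notation $W$ for the result. Then $W\eta=\beta+Wg_1(W)$, where the scalar $\beta$ and the polynomial $g_1$ are divisible by $t$. With $\alpha=\eta-g_1(W)$ we obtain
\[ W\alpha=\beta,\qquad \alpha^2=\rho\,\alpha+g(W).\]
Here $\rho$ is a scalar, and $g$ is a polynomial of degree $n-1$ with invertible leading coefficient. Let $(w_i,\alpha_i)$, $i=1,\dots,n+1$, be the joint eigenvalues of $(W,\alpha)$. They are Puiseux series in $t$ of positive order. By \eqref{du},
\[ \p_t(w_i-w_j)=\alpha_i-\alpha_j+g_1(w_i)-g_1(w_j),\]
and therefore
\begin{equation}\label{ord}
\ord(\alpha_i-\alpha_j)=\ord(w_i-w_j)-1 .
\end{equation}
In particular, $w_i=w_j$ if and only if $\alpha_i=\alpha_j$.

Suppose $\beta\neq0$. Then $\alpha=\beta/W$, so $W$ generates $M_1$ over $\Bbbk((t))$. It satisfies the equation $W^2g(W)+\beta\rho W-\beta^2=0$ of degree $n+1$, and hence $\sum\ord w_i=2\ord\beta$. For $w_i\neq w_j$, \eqref{ord} becomes
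\[ \ord w_i+\ord w_j=\ord\beta+1 .\]
So there cannot be two disjoint pairs of unequal eigenvalues. As $n+1\geq4$, at least $n$ eigenvalues coincide. Since $W$ is a generator, it has a Jordan block of size at least $n$, and $\n^{n-1}\neq0$.

Suppose $\beta=0$. Then $Wg(W)$ is the minimal polynomial of $W$, up to a unit. We claim that $W$ is nilpotent. If not, note that $\alpha_i=0$ whenever $w_i\neq0$, so by \eqref{ord} all nonzero $w_i$ are equal, say to $w_1$. The quotient $M_1/WM_1$ has the basis $1,\alpha$, with $\alpha^2=\rho\alpha+g(0)$. By \eqref{ord} the two roots of this quadratic equation coincide and have order $\ord w_1-1$. Thus $\ord g(0)=2\ord w_1-2$. In particular $g(0)\neq0$, so all roots of $g$ equal $w_1$, and $\ord g(0)=(n-1)\ord w_1$. This is impossible. So $W$ is nilpotent, while $W^{n-1}\neq0$ already at $t=0$.

Thus (A) fails for even $n$ as well.

{\bf (iv)} Let the index be $2$ and the $d_i$ be odd. Then $n=\ell+1$ is odd, $H=H_{amb}$, and the factor $M_0$ has $\m^{n-2}\neq0$. Over $\CC[[\tau,z]]$ the connection splits according to the eigenvalues of $U$ at $\tau=0$. Let $M$ be the summand which lifts $M_0$, and let $e\in M$ lift the unit. The operators
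\[ \theta=\nabla+\lambda/z,\qquad \theta_\alpha=\nabla_\alpha-(\p_\alpha\lambda)/z \]
commute. Property (B) would mean that $n/2$ is an eigenvalue of $\theta$ on Laurent series with values in $M$, over the generic point.

At $\tau=0$ the module is hypergeometric \cite{G96}. With $Q$ restored and $\vartheta=\nabla_{Q\p_Q}$, the section $1$ is annihilated by
\[ (z\vartheta)^{n+1}-Q\prod_i d_i\prod_{k=1}^{d_i-1}(d_iz\vartheta+kz)\quad\text{and by}\quad \nabla+2\vartheta+n/2 .\]
So $M$ is regular singular at $\tau=0$, and its $\ell$ exponents modulo $\ZZ$ are
\[ 2k/d_i-n/2,\qquad 0<k<d_i .\]
None of them is congruent to $n/2$, since the $d_i$ are odd.

The exponents do not change with $\tau$. Indeed, $z\theta\equiv-W$ modulo $z$, so the vectors $z^j\theta^je$, $j<\ell$, form a basis of $M$. The vector $z\theta_\alpha e$ reduces modulo $z$ to a nilpotent element of $M_0$, by \eqref{du}. It follows that $\theta_\alpha e=L_\alpha e$, where $L_\alpha$ is a polynomial in $\theta$ with coefficients in $\CC[[\tau,z]]$. Let $L=\theta^\ell+\cdots$ be the operator of order $\ell$ which annihilates $e$. Applying $\theta_\alpha$ to $Le=0$, we see that $-\p_\alpha L$ is the remainder of $LL_\alpha$ on right division by $L$. At $\tau=0$ the coefficients of $L$ have no pole in $z$. By induction on the order in $\tau$, they have none at all. Modulo $z$ the operators $L$ and $L_\alpha$ commute, so the remainder vanishes at $z=0$. Thus the indicial polynomial is constant, and (B) fails. \qed

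\medskip

The operators $\A_i$ for the Novikov variables come from \cite{GT,IMT}, and Theorem 1 rests on the adelic characterization of Givental and Tonita. For quasimaps to quiver varieties, the spectrum of the curvature was found by Koroteev and Smirnov \cite{KS}. Bai and Lee \cite{BL} interpreted the quasimap curvature as a quantum Adams operation. The Lemma adapts Katz's proof of the regularity theorem \cite{Ka} to $q$-differences. Reduction modulo $p$ was applied to the quantum connection of {\em monotone} symplectic manifolds by Chen \cite{Ch} and by Pomerleano and Seidel \cite{PS}; the latter bound the Jordan blocks of its formal monodromy. Theorem 2 needs no positivity of $c_1$, and this is what allows us to apply it to arbitrary centers of blow-ups.

The strategy of Theorem 3 is that of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. The lectures \cite{CKK} survey its applications in low dimensions, including the use of exponents and the persistence of a cyclic factor, as in step (ii). The symmetric reduction in step (iii) is due to Hu \cite{Hu}. Irrationality was known for the cubic and quartic threefolds \cite{CG,IM}, and for all smooth hypersurfaces of index one \cite{dF}. It was also known for smooth complete intersections of index one whose dimension is large compared with the codimension \cite{Zh}, and for general hypersurfaces of index two in large dimension \cite{Pu}.

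Theorem 2 is an integer-valued relative of the conjecture, stated in \cite{CKK}, that the spectral dimension of the quantum connection is at most $\dim X$. We have not proved that conjecture. Our argument also leaves open the case of index two when some degree is even.

\end{document}
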